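# Recognizing k-map graphs in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $k$-map graph is the touching graph of a family of regions in the plane, at most $k$ of which meet at any point. Recognizing these graphs has been open for every fixed $k\ge5$. We give an $O(n^6)$-time algorithm for every fixed $k$, and a polynomial-time algorithm when $k$ is part of the input. We also recognize unrestricted map graphs, and construct a map, in time $O(n^6)$. The only previous algorithm for that problem has exponent about 120. The main tool is an exchange theorem for two different maps of the same graph.

## 1. Introduction

A *map graph* has as vertices a family of interior-disjoint closed discs on the sphere, two being adjacent when they touch. It is a *$k$-map graph* if the discs can be chosen so that at most $k$ meet at any point. These classes were introduced by Chen, Grigni and Papadimitriou [5].

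A *witness* of $G$ is a family of cliques of size at least two, called *points*, that covers all edges of $G$ and has a planar vertex–point incidence graph. It is a *$k$-witness* if all points have size at most $k$. For $k\ge3$, a graph is a $k$-map graph if and only if it has a $k$-witness [5]. The case $k=\infty$ gives all map graphs.

Our starting point is the work of Cabello, Dobler, Fijavž, Hamm and Wagner [4] on 1-planar drawings in which the ends of each crossing induce a prescribed subgraph. They give algorithms parameterized by treewidth. They ask whether that parameter is necessary, and what happens beyond 1-planarity. The one case known to be polynomial is that in which every crossing induces a clique, and these are the 4-map graphs. We show that, for clique crossings, neither bounded treewidth nor 1-planarity is needed.

**Previous results.**

- Thorup [17] gave a polynomial-time algorithm for unrestricted map graphs in an extended abstract. Its exponent is estimated at about 120. As discussed in [1], a complete proof has not appeared, the algorithm returns no witness, and it does not handle a bound on $k$. Finding a faster algorithm is a well-known open problem [1, 8, 12].
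- Cubic algorithms are known for hole-free 4-map graphs [6] and for 4-map graphs [3].
- Linear algorithms are known for outerplanar witnesses [12] and for input graphs of bounded treewidth [1]. The latter paper records that recognition of $k$-map graphs is open for every fixed $k\ge5$.

**Theorem 1.** *Given an $n$-vertex graph $G$ and an integer $k\ge3$, one can find a $k$-witness of $G$, or decide that none exists, in time $O(n^6)+k^{O(1)}n^2$. For $k=\infty$ the time is $O(n^6)$.*

In particular, the least $k$ for which $G$ is a $k$-map graph is computable in polynomial time. The constants are very large. We do not settle the hole-free variant, or the almost-full and bowtie crossing types of [4].

**Method.** The outer scheme is standard. It combines iterative compression [13] with irrelevant vertices [14], as in algorithms for crossing number and planarization [9, 11].

The difficulty is that witnesses are not rigid. For example, take the square of a path $s_1s_2\dots s_l$ and add two nonadjacent vertices $u,w$ joined to all of it. The triples $\{s_i,s_{i+1},s_{i+2}\}$ can be completed to points by $u$ and $w$ alternately, in two ways. A local choice can therefore force arbitrarily many others. Our new ingredient, Theorem 2, shows that such forced changes stay within a small part of the graph. Section 4 uses this to glue witnesses, and Section 5 solves the instances that remain.

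## 2. Preliminaries

We identify a witness with its incidence graph. A *vertex* is a vertex of the represented graph, and a *node* is a vertex or a point. By Euler's formula a witness has size $O(n)$. Restricting a $k$-witness to an induced subgraph gives a $k$-witness, after discarding duplicates and sets of size below two. An edge is *private* to a point $p$ if $p$ is the only point of the witness containing it.

**Drawings.** An embedded witness gives a drawing of the graph. Assign each edge to a point containing it, and route it along the two incidences, using a straight chord in a small disc around the point. Adjacent edges do not cross. Disjoint edges cross at most once, and only if they are assigned to the same point. We constantly use the following consequence:

> The four ends of two crossing edges form a clique.

**Bridges.** A *bridge* of a cycle $\Gamma$ is a chord, or a component of the rest of the graph together with its edges to $\Gamma$. Two bridges *overlap* if they have three common attachments, or four distinct attachments that alternate between them along $\Gamma$. We use the classical criterion (see [2]): a graph is planar if and only if $\Gamma$ together with any one bridge is planar and the overlap graph is bipartite. The possible assignments of bridges to the two sides of $\Gamma$ are then the proper 2-colourings of the overlap graph.

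## 3. The exchange theorem

Let $H$ and $\tilde H$ be witnesses of graphs $G$ and $\tilde G$. A point is *common* if it belongs to both. Call $H$ *trim* if every member of every non-common point $p$ of $H$ is an end of an edge private to $p$.

**Theorem 2 (Exchange).** *Suppose that $H$ is trim. Let $R$ be a connected vertex set and let $D$ be a component of both $G-R$ and $\tilde G-R$, with $G[R\cup D]=\tilde G[R\cup D]$. Let $K\subseteq D$ be a point of $\tilde H$ that is contained in no point of $H$. Assume:*

**(F)** *$G$ has two paths from $K$ to $R$ such that every vertex within distance 3 of both paths is at distance at least 10 from $R$.*

*Then $G$ has a witness that contains $K$ and all common points, and in which every point is a point of $H$, a point of $\tilde H$, or a pair. It can be computed in time $O(n^3)$.*

We may assume that $G$ is connected, leaving other components unchanged. Fix embeddings of $H$ and $\tilde H$ on the sphere. We will enclose $K$ by a short closed curve in $H$ and replace everything behind the curve by the corresponding part of $\tilde H$.

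### 3.1 Frames

Let $B\supseteq R$ be a connected set of nodes of $H$, and let $T$ be the set of nodes outside $B$ with a neighbour in $B$. A *frame* consists of $B$ and a simple closed curve $\gamma$ that avoids $B$ and the interiors of all edges incident with $B$, subject to the following conditions.

1. The curve passes through a set $C=\{c_1,\dots,c_m\}$ of vertices in this cyclic order, where $1\le m\le4$. The graph $G[C]$ is connected. If $m=4$, it is the cycle $c_1c_2c_3c_4$.
2. Each arc $\gamma_j$ from $c_j$ to $c_{j+1}$ is *solid* or *open*. A solid arc is a path $c_jq_jc_{j+1}$ of $H$ with $q_j\in T$ and $q_j\cap C=\{c_j,c_{j+1}\}$. An open arc is just a curve, and may cross other parts of $H$.
3. Every node of $T$ is in $C$ or is one of the points $q_j$.

Thus $B$ lies in one disc $\Delta$ bounded by $\gamma$. Write
$$A=V(G)\setminus B,\qquad Q_j=q_j\cap A,\qquad Y_j=q_j\cap B,\qquad Y=\bigcup_jY_j,$$
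with $Q_j=Y_j=\emptyset$ for open arcs. A point of $B$ has all its members in $B\cup C$. A point outside $B\cup T$ is contained in $A$.

The frame *hides* $K$ if $K\subseteq A$. In that case both paths in (F) meet $C\cup\bigcup Q_j$, so $C$ is at distance at least 10 from $R$. Also $G[A]$ is connected, so $A\subseteq D$.

A *leg* of a vertex $y\in B$ is an edge $yq_j$ of $H$, or a path $yrc$ with $r\in B$ and $c\in C$. For $v\in C\cup Y$, let $W_v$ be the component containing $R$ of $G-A-N[v]$. Call a frame *tight* if the following hold.

- **(T1)** No point of $B$ contains two vertices of $C$.
- **(T2)** All legs of a vertex $y\in B$ end on one closed arc $\gamma_j$.
- **(T3)** If $C$ is a clique, no edge joins $Y_i$ to $Y_j$ for $i\ne j$.
- **(T4)** Let $m\ge3$, let $c_jc_{j+1}$ be an edge, and let $z\in B\setminus Y$ be adjacent to both its ends. Fix a path $c_j\alpha z\beta c_{j+1}$ of $H$, and let $I_z\subseteq\Delta$ be the open region between this path and $\gamma_j$. Then $R$ avoids $I_z$.
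- **(T5)** Suppose $W_v\cap Y=\emptyset$ and $N(W_v)\subseteq N(v)$. If $v\in C$, then $C-v\subseteq N(W_v)$. If $v\in Y$, then $m\le2$ and only one arc is solid.

By (T2), the sets $Y_j$ are disjoint and
$$N(y)\cap A=Q_j\quad\text{for all } y\in Y_j. \tag{1}$$
The neighbours in $A$ of any other vertex of $B$ are among the two ends of one arc.

**Lemma 3.** *A frame hiding $K$ can be turned into a tight frame hiding $K$ in time $O(n^3)$.*

*Proof.* From the first violated condition we construct a frame with $B'\subseteq B$ and lexicographically smaller $(|B'|,m')$.

For (T1)–(T4), we cut $\Delta$ along a few paths through $B$ and pass to the region containing $R$. Its boundary is the new curve, and $B'$ is the component containing $R$ of what remains of $B$. Points on the new curve with no neighbour in $B'$ become parts of open arcs. In all five constructions the new frame vertices are within distance 2 of $C$, so $R$ is not cut. We check conditions 1 and 2.

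*(T1).* Cut along all edges from the offending point $r$ to $C$. Each region has consecutive vertices of $C$ on its boundary, and exactly the first and last belong to $r$. This gives a frame.

*(T2).* Cut along one leg of $y$ for each possible end. No region has all of $C$ on its boundary, since otherwise all legs would end on one closed arc. So the new frame vertices are $y$ and at most $m-1$ consecutive vertices of $C$, of which exactly the first and last are adjacent to $y$. If there are four in total, they induce a cycle. Each point on the new curve that is adjacent to $B'$ contains only its two neighbouring frame vertices, by (T1) and because the two legs are consecutive.

*(T3).* Here $m\le3$. Suppose $y\in Y_1$ and $y'\in Y_2$ share a point $r$. By (T2), $r\in B$. Cut along $q_1yry'q_2$, and also along the edge from $r$ to $C$ if there is one. By (1), such an edge ends in $Q_1\cap Q_2$. Every region has a clique of at most three frame vertices, except for the region $c_1yy'c_3$ when $m=3$. That 4-cycle is induced, by (1).

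*(T4).* Use the boundary of $I_z$.

*(T5).* Put $S=N(W_v)$, a nonempty subset of $B\cup C$. Contract $W_v$ and all points meeting it to a node $o$. Form a plane graph $\Omega$ in $\Delta$ with four layers:

- the vertex $v$;
- the points of $B\cup T$ that contain $v$ and meet $S$;
- the set $S$;
- the node $o$.

Keep the edges between consecutive layers, without parallel edges. If $z\in S$ shares no such point with $v$, then $v,z$ are the ends of an open arc, and we treat that arc as a point $\{v,z\}$.

Directed along the layers, $\Omega$ is acyclic with one source and one sink. By Euler's formula, each face is bounded by two directed paths with common ends. So the face $f$ containing the exterior of $\Delta$ has on its boundary at most $v$, two points $\pi,\pi'$, two vertices $z,z'\in S$, and $o$.

Delete these boundary nodes, other than $o$, from $H$, and let $B'$ be the component containing $R$. All neighbours of $o$ lie in $S$, so $B'$ does not enter $f$. Every node of $T$ lies in the closure of $f$. Hence $B'\subseteq B$. There are four cases.

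- If $S=\{z\}$, then $z$ is the only neighbour of $B'$. Take a small loop at $z$.
- If $f$ is bounded by a cycle $v\pi z\pi'$, take this cycle.
- If $z\ne z'$ and one of the two points, say $\pi$, contains both, the cycle $oz\pi z'$ shows that $B'$ attaches only to the path $z\pi z'$.
- Otherwise $B'$ attaches only to the chordless path $z\pi v\pi'z'$.

In the last two cases, $B'$ reaches the interior of the path from one side only. Close the path by an open arc running along its other side.

We obtain a frame in which $C'-v\subseteq S\cap T'$ and every point of $T'$ contains $v$. Suppose it is not an improvement. Then $B'=B$, $m'\ge m$ and $C'-v\subseteq C$. If $v\in C$, this forces $C'=C$, so $C-v\subseteq S$. If $v\in Y$, then $v\in B'$ and so $v\notin C'$. Then $m\le m'\le2$ and $T$ contains only one point. In both cases (T5) holds.

There are $O(n)$ improvements. Each is found with $O(n)$ searches in $H$. ∎

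**Lemma 4.** *A frame hiding $K$ exists and can be found in time $O(n^3)$.*

*Proof.* Let $K_0\subseteq K$ be minimal among the subsets contained in no point of $H$. Then $|K_0|\ge3$. Choose distinct $a,b,c\in K_0$ and points containing $K_0-a$, $K_0-b$ and $K_0-c$. With $a,b,c$, these points form a chordless 6-cycle of $H$. By (F), $K$ is at distance at least 10 from $R$, so this cycle defines a frame.

Apply the cuts for (T1), and those for (T2) and (T3) with $y,y'\in K$, as long as possible. Throughout, $C\subseteq K$ and $|K\cap A|\ge3$. At the end, a vertex $y\in K\cap B$ has at least three neighbours in $A$. By (T2), $y$ lies in some $Y_j$ and $K\cap A\subseteq Q_j$. By (T3), the index $j$ is the same for all such $y$. Thus $K\cap B\neq\emptyset$ would imply $K\subseteq q_j$, a contradiction. ∎

Fix a tight frame hiding $K$.

### 3.2 The new witness

Let $\mathcal P$ consist of the points of $\tilde H$ inside $A$ that are common or are contained in no $Q_j$. If an edge $c_jc_{j+1}$ lies in no member of $\mathcal P$ and in no $q_i$, call it a *virtual point*. Let $H'$ consist of the points in $B\cup T$, the points in $\mathcal P$, and the virtual points.

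This family of cliques contains $K$ and every common point. It covers every edge with an end in $B$. An edge inside $A$ lies in a point of $\tilde H$. If that point is inside $A$, the edge is covered by $\mathcal P$ or by some $q_j$. Otherwise the ends of the edge have a common neighbour in $B$. By (T2), the edge then lies in some $Q_j$ or equals some $c_jc_{j+1}$, and is again covered.

It remains to prove that $H'$ is planar. Put $J=H'-B$, so that $q_j$ has neighbourhood $Q_j$ in $J$. It suffices to draw $J$ in a disc with $T$ on the boundary, in the order given by $\gamma$. We first put $T$ on one face, and then correct the order.

### 3.3 Putting T on one face

A *path from $R$* has only its first vertex in $R$. All such paths below end in $D$. They therefore lie in $R\cup D$ and can be drawn using $\tilde H$.

Consider the edges of $G$ with one end in $B$ and the other in $B\cup C$. Call such an edge *allowed* if it lies in no $q_j$, or lies in a common point belonging to $B$. For $t\in T$, let $P_t$ be a shortest path of allowed edges from $R$ to $t$ if $t$ is a vertex, and from $R$ to $Y_j$ if $t=q_j$. All its vertices other than $t$ are required to be in $B$.

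These paths exist. Since $B$ is connected, there is a path whose steps $zz'$ use points $r\in B$, with $z\in B$. If a step is not allowed, then $z,z'\in q_j$ for some $j$, and $r$ is not common. By trimness, some edge $z'z''$ is private to $r$. Then $z''\notin q_j$, and (1) applied to $z$ gives $z''\in B$. Both $zz''$ and $z''z'$ are allowed, so they can replace the step.

Let $y_j$ be the end of $P_{q_j}$. It is the only vertex of that path in $Y_j$. Every edge at a vertex of $B\setminus Y$ is allowed, so no $P_t$ has a chord at such a vertex.

**From now on, crossings refer to the drawing of $G[R\cup D]$ given by $\tilde H$.** In this drawing, assign an edge to a common point belonging to $B$ whenever possible. By (T1), such an edge crosses no edge of $G[A]$. Hence:
$$\text{an allowed edge contained in some } q_j \text{ crosses no edge of } G[A]. \tag{2}$$

Draw $J$ as follows. Keep $A$ and $\mathcal P$ as they are in $\tilde H$. Draw each virtual point along the corresponding edge. Place $q_j$ at $y_j$, and use the edges $y_js$ for $s\in Q_j$.

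We need one observation twice. If an edge joins $Y_i$ to $Y_j$ with $i\ne j$, then $C$ is not a clique by (T3). So $G[C]$ is a 4-cycle or a three-vertex path, and
$$\text{there are nonadjacent } a\in C\cap Q_i \text{ and } b\in C\cap Q_j. \tag{3}$$
Then $a\notin Q_j$ and $b\notin Q_i$. By (1), $a$ has no neighbour in $Y_j$ and $b$ has none in $Y_i$.

**Lemma 5.** *This drawing of $J$ has no crossings.*

*Proof.* Neither the virtual points nor the edges $y_js$ are routed through points of $\mathcal P$. Two virtual points cannot cross, since $C$ is not a 4-clique. If a virtual point crossed $y_js$, it would lie in $Q_j$ by (1), contrary to its definition.

Suppose $y_is$ crosses $y_js'$. Then $s,s'\in Q_i\cap Q_j$. Take $a,b$ from (3). The triangles $y_ias$ and $y_jbs'$ are vertex-disjoint. Since $a$ is adjacent to neither $y_j$ nor $b$, and $b$ is not adjacent to $y_i$, they cross exactly once. This is impossible for two closed curves. ∎

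The set $R$ is connected and far from $C$. It lies in one face of $J$, and on one side of each triangle considered below.

**Lemma 6.** *Let $m\ge3$.*

*(a) Let $a,b\in C$ be distinct, where $b$ is the non-neighbour of $a$ in $C$ if there is one. There is a path from $R$ to $b$ whose other vertices lie in $W_a$, with only the last of them possibly in $Y$.*

*(b) Let $c_jc_{j+1}$ be an edge. Let $P$ be a path from $R$ to $C\cup(Y\setminus Y_j)$ whose other vertices lie in $B$, with no chord at a vertex of $B\setminus Y$. Then every edge of $P$ that crosses $c_jc_{j+1}$ lies in $Y_j$.*

*(c) The path $P_t$ crosses no edge of $G[A]$, except possibly $c_jc_{j+1}$ when $t=q_j$.*

*Proof.* (a) If $W_a$ meets $Y$, follow a path in $W_a$ to its first vertex in $Y$, say in $Y_j$. Then $a\notin Q_j$, so $b\in Q_j$ and we can append $b$. Otherwise $N(W_a)\subseteq N(a)\cup C$. Either this set contains the non-neighbour $b$, or (T5) applies. In both cases $b\in N(W_a)$.

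(b) Both ends $z,z'$ of a crossing edge are adjacent to $c_j$ and $c_{j+1}$. Both lie in $B$, since no vertex of $B$ has three neighbours in $C$. Suppose $z\notin Y_j$. Then $z\notin Y$ by (1), so $I_z$ is defined, and it contains $Y_j$. If also $z'\notin Y_j$, the regions $I_z$ and $I_{z'}$ are nested. So we may assume $z'\in I_z$.

Neither end of $P$ lies in $I_z$, using (T4) for the first end. Follow $P$ from $z'$, away from $z$, to the first vertex $z''\notin I_z$. By planarity of $H$, this vertex is $c_j$, $c_{j+1}$, or a member of one of the points $\alpha,\beta$ bounding $I_z$. Hence $zz''$ is a chord, a contradiction.

(c) Edges inside $C$ are handled by (b) and (2). Consider the first edge $zz'$ of $P_t$, traversed from $z$ to $z'$, that crosses an edge $ss'$ of $G[A]$ with $s\notin C$. Its ends in $B$ are adjacent to $s$ and so lie in $Y$. By (1) and (2), we have $z\in Y_i$ and $z'\in Y_j$ with $i\ne j$. In particular $t\ne q_i$ and $s,s'\in Q_i\cap Q_j$.

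Take $a,b$ from (3) and consider the triangle $ass'$, which lies inside $Q_i$.

- The part of $P_t$ before $z$ does not cross it.
- The edge $zz'$ crosses it exactly once, since $z'$ is not adjacent to $a$.
- The edge $z'b$ does not cross it. Indeed, $b$ is not adjacent to $a$, and the point assigned to $ss'$ contains $z$ and therefore not $b$.

So the triangle separates $R$ from $b$. The path from (a) crosses no edge at $a$, so it must cross $ss'$. The crossing edge does not contain $b$, and both its ends are adjacent to $s$. The path then has two vertices in $Y$, a contradiction. ∎

**Lemma 7.** *Let $m\ge3$, let $\gamma_1$ be solid, and let $s\in Q_1-c_1$. The triangle $\Theta=y_1c_1s$ does not separate $R$ from any of the following:*

- *$c_3$;*
- *$c_2$, if $s\ne c_2$;*
- *$y_j$, if $\gamma_j$ is solid and contains $c_3$ but not $c_1$.*

*Proof.* Note that $c_3$ is not adjacent to $y_1$.

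*The vertex $c_3$, when $s\ne c_2$.* Take the path of Lemma 6(a) with $a=c_1$ and $b=c_3$. It crosses no edge at $c_1$. An edge crossing $y_1s$ would avoid $c_3$ and have both ends in $Y$, which is impossible.

*The vertex $c_3$, when $s=c_2$.* By (T5), $W_{y_1}$ meets $Y\setminus Y_1$ or has a neighbour in $C\setminus Q_1$. The first alternative implies the second. Take a shortest path from $R$ through $W_{y_1}$ to $C\setminus Q_1$. It crosses no edge at $y_1$. It avoids $Y_1$, so by Lemma 6(b) it does not cross $c_1c_2$. If $m=4$ and it ends at $c_4$, append $c_4c_3$. That edge does not cross $\Theta$, since $c_3$ is adjacent to neither $c_1$ nor $y_1$.

*The vertex $c_2$.* If $c_1c_3$ is not an edge, then $c_2c_3$ is an edge, and it does not cross $\Theta$ for the same reason. Otherwise $m=3$, and we use Lemma 6(a) with $a=c_1$ and $b=c_2$. The only possible crossing is between $y_1s$ and a last edge $yc_2$ with $y\in Y_2$. But then $C$ is a clique and $y$ is adjacent to $y_1$, contrary to (T3).

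*The vertex $y_j$.* The edge $y_jc_3$ does not cross $\Theta$, since $y_j$ is not adjacent to $c_1$ and $c_3$ is not adjacent to $y_1$. ∎

**Lemma 8.** *All nodes of $T$ lie on one face of $J$.*

*Proof.* This is trivial for $m=1$. Otherwise we show that no cycle of $J-t$ separates $t\in T$ from $R$. Then all of $T$ lies on the face containing $R$.

Let $m\ge3$. Perturb $P_t$ slightly where it passes through a vertex $y_j$. Consider a point $q_j\ne t$. By Lemma 7 and its mirror image, there is $c\in\{c_j,c_{j+1}\}-t$ such that no triangle $y_jcs$ with $s\in Q_j\setminus\{c,t\}$ separates the ends of $P_t$. By Lemma 6(c), $P_t$ does not cross $cs$. So $P_t$ crosses all edges $y_js$ with $s\in Q_j-t$ with the same parity.

A cycle of $J-t$ uses zero or two of these edges for each $j$. The path $P_t$ crosses none of its other edges, by Lemma 6(c) and because $P_t$ uses no point of $\mathcal P$. Thus it crosses the cycle an even number of times.

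Let $m=2$. If $t=c_1$, then (T5) gives a path from $R$ to $c_1$ through $W_{c_2}$. No vertex of $W_{c_2}$ has a neighbour in $A-c_1$, so this path crosses no cycle of $J-t$. If $t=q_1$ and $\gamma_2$ is open, there is no virtual point, and $P_t$ crosses no edge of $J-t$. If $t=q_1$ and $\gamma_2$ is solid, then (T5) forces $W_{y_2}$ to meet $Y_1$. By (T3) it contains all of $Y_1$, and a path to $y_1$ in $W_{y_2}$ crosses no edge of $J-t$. The other cases are symmetric. ∎

### 3.4 Correcting the order

Let $J^+$ be $J$ with a new node $o$ joined to $T$. It is planar by Lemma 8.

**Lemma 9.** *The graph $J^+$ has an embedding in which the cyclic order at $o$ is the order of $T$ on $\gamma$.*

*Proof.* Assume $|T|\ge4$, as otherwise there is only one order up to reflection. If $m=4$, or if all arcs are solid, then $J$ has a cycle through $T$ in the required order. With $o$ it forms a subdivided wheel, which forces that order.

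So let $m=3$ and $C=\{u,h,w\}$, where the arc from $w$ to $u$ is open and $h$ is adjacent to $u$ and $w$. By (T5) for $v=h$, we have $u,w\in T$. At least one arc is solid, say $uq_1h$. Let $M$ be the path $q_1hq_2$ if the arc from $h$ to $w$ is solid. Otherwise let $M=q_1h$, in which case $h\in T$.

Let $J_0^+$ be obtained from $H$ by contracting $B$ to $o$ and deleting parallel edges. Both $J^+$ and $J_0^+$ contain the cycle $\Lambda$ formed by $M$ and $o$. In $J_0^+$:

> (∗) The vertices $u,w$ lie on one side of $\Lambda$, and the chord $oh$, if present, lies on the other.

It suffices to achieve (∗) in $J^+$. The order of $u$ and $w$ is then forced, because the edge $uq_1$ is disjoint from a path of length at most two from $w$ to the other end of $M$.

Call a bridge of $\Lambda$ *long* if it attaches to both ends of $M$. We claim that the bridges in $J^+$ and $J_0^+$ have the same vertex sets and attachments, except that long bridges of $J_0^+$ may merge or gain the attachment $h$.

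Call an edge of $G[A]$ *free* if it lies in neither $Q_1$ nor $Q_2$. Both graphs cover every free edge by a point off $M$, and both contain all common points inside $A$. Let $p$ be any other point off $M$ in either graph. It is contained in neither $Q_1$ nor $Q_2$, by trimness or by construction.

- If $p$ has a member outside $Q_1\cup Q_2$, that member is not $h$ and is joined to all other members by free edges.
- Otherwise, free edges join all of $p\setminus Q_1$ to all of $p\setminus Q_2$, so these vertices lie in one long bridge. Every remaining member of $p$ is in $Q_1\cap Q_2$, so it is $h$ or lies in a long bridge. In $J_0^+$ there are no such remaining members, by trimness.

This proves the claim.

Let $U,U'$ be the bridges of $J^+$ containing $u,w$. If $U=U'$, it is long and overlaps the chord $oh$ if present, so (∗) holds. Assume $U\ne U'$. The corresponding bridges of $J_0^+$ are distinct and do not overlap, by (∗).

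If $U$ is long, it follows that $U'$ attaches only to $o$ and the last node of $M$. Then $U'$ overlaps nothing and can be moved to the side of $U$, giving (∗). The case that $U'$ is long is symmetric.

Suppose neither is long. If $M=q_1h$, or if there is no long bridge, then $U$, $U'$ and the possible chord overlap nothing and can be placed freely. Otherwise, those among $U,U'$ that attach to $h$ overlap a fixed long bridge and so lie on the same side. The others can be placed freely. This gives (∗), unless the chord $oh$ is present and one of $U,U'$ attaches to $h$. But then, in $J_0^+$, a long bridge would overlap two bridges lying on opposite sides of $\Lambda$, which is impossible. ∎

We can now draw $J$ in the disc complementary to $\Delta$. Hence $H'$ is planar, and Theorem 2 is proved.

## 4. Gluing witnesses

Let $x\in V(G)$, and suppose a $k$-witness of $G-x$ has a $g\times g$ grid minor, where $g=10^4$. Extend the branch sets to a partition of their component $F$ into connected sets, as in [7]. Each node of $F$ then has a *position* in the grid. Distances between positions are measured in the maximum norm. Vertices keep their positions when we later change the witness.

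Contracting the branch sets gives a planar supergraph of the grid, in which every additional edge at an interior position is a diagonal of a unit square. So, away from the boundary, adjacent vertices of $G-x$ have positions at distance at most 2.

For a connected set $L$ of positions, let $V(L)$ consist of the vertices positioned in $L$ and the members of the points positioned in $L$. This set is connected in $G-x$, and its vertices have positions within distance 1 of $L$.

**Lemma 10.** *Let $\sigma$ be a position at distance at least 1000 from the boundary, and let $100\le r\le500$. Every embedded witness of $G$ or of $G-x$ has a cycle whose vertices are at distance between $r-1$ and $r+1$ from $\sigma$, and which separates the vertices of $F$ at distance at most $r-50$ from those at distance at least $r+50$.*

*Proof.* Take $\sigma$ as the origin. The positions $(0,r),(r,0),(0,-r)$ cut the square of radius $r$ into three arcs. Join them to the origin by straight segments. Join them also to $(r+50,0)$, going straight out to the square of radius $r+50$ and then along its eastern half. This is a subdivision of $K_5$ minus an edge, in which paths representing disjoint edges are at distance at least 50.

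Using the sets $V(L)$, lift the branch positions to vertices and the nine paths to paths of $G-x$. Route these through the given witness. Walks representing disjoint edges are disjoint. The closed walk formed by the three arcs must separate the two remaining branch vertices. Otherwise we could add a tenth curve and draw $K_5$ with disjoint edges never meeting, contrary to the Hanani–Tutte theorem.

This closed walk therefore contains a separating cycle. Each of the two vertex sets in the statement is connected to its branch vertex through vertices with no neighbour on the cycle. ∎

Consider the boxes of radius 1000 around $(2500,5000)$ and $(7500,5000)$. If they contain neighbours $a$ and $b$ of $x$ respectively, then $G$ has no witness. Indeed, Lemma 10, centred at $a$ with $r=100$, would give a cycle separating $a$ from $b$. The path $axb$, routed through the witness, avoids that cycle.

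Otherwise, let $\sigma$ be the centre of a box containing no neighbour of $x$, and choose $v\in V(\{\sigma\})$.

**Theorem 11 (Gluing).** *From $k$-witnesses $H^x$ of $G-x$ and $H^v$ of $G-v$, a $k$-witness of $G$ can be computed in time $O(n^4)$.*

*Proof.* The *level* of a vertex is the distance of its position from $\sigma$. Vertices without a position, including $x$, have level $\infty$. The *zone* is the set of vertices with level in $[400,600]$.

*Step 1: make the witnesses agree on all points meeting the zone.* Trim both witnesses by repeatedly deleting from a non-common point a member that has no private edge in it. This takes time $O(n^3)$.

If a non-common point meets the zone, choose a largest one, $K$. It is contained in no point of the other witness. Such a point would be larger and would meet the zone, so it would be common, and then $K$ would have no private edge. In particular $|K|\ge3$.

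Let $\tau$ be the position of a zone vertex of $K$. Let $R=V(L)$, where $L$ is the set of positions at distance 100 or 101 from $\tau$. The component $D$ of $G-R$ containing $K$ lies within distance 100 of $\tau$. So $R\cup D$ contains neither $x$ nor $v$.

Lift the two horizontal segments from $\tau$ to $L$ to paths from $K$ to $R$. A vertex within graph distance 3 of both has position within distance 7 of $\tau$. Hence (F) holds.

Apply Theorem 2 to insert $K$ into the other witness, which remains a $k$-witness, and repeat. The sum of $|p|-2$ over all non-common points is initially $O(n)$. Trimming does not increase it, and each exchange decreases it. The process therefore stops after $O(n)$ rounds.

*Step 2: paste.* Let $H$ consist of the points of $H^x$ containing a vertex of level at most 600, and the points of $H^v$ containing a vertex of level at least 400. These cliques cover all edges of $G$. We show that $H$ is planar.

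Let $\Gamma$ be the cycle of $H^x$ given by Lemma 10 for $r=500$. It also belongs to $H^v$ and to $H$. Let $X=V(L)$, where $L$ is now the set of positions at distance 560 or 561 from $\sigma$. This set is connected through common points off $\Gamma$, and every path from a higher level to a lower level meets it.

The graphs $H$ and $H^x$ agree up to level 600. So their bridges of $\Gamma$ containing $X$ have the same attachments and the same vertices below level 560. By the choice of $\Gamma$, these bridges have no vertex of level at most 450. Hence this bridge of $H$, together with $\Gamma$, is a subgraph of $H^v$ and is planar.

All other bridges with attachments are the same in $H$ and $H^x$. Thus their overlap graph is that of $H^x$, and it is bipartite. Each remaining component of $H$ avoids $X$ and lies in one of the two witnesses. By the bridge criterion, $H$ is planar. ∎

## 5. Witnesses of bounded treewidth

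The algorithm of [1] does not suffice for unbounded $k$, because a witness of bounded treewidth can represent arbitrarily large cliques.

**Proposition 12.** *Fix $\omega$. Given $G$, $x$, $k$ and a witness of $G-x$ with a tree decomposition of width $\omega$, one can find a $k$-witness of $G$, or decide that none exists, in time $O(n^3)+k^{O(1)}n$. For $k=\infty$ the time is $O(n^3)$.*

In this section, "bounded" means bounded in terms of $\omega$ alone.

Hang each vertex as a leaf from a bag containing it, hang $x$ anywhere, and make the tree binary. This gives a rooted binary tree $\mathcal T$ with leaf set $V(G)$. For the cut defined by any subtree, there are $\omega+2$ vertices and $\omega+1$ cliques (or fewer) such that every edge across the cut meets one of the vertices or lies in one of the cliques.

Suppose $G$ has a $k$-witness. Choose one, $H^*$, minimizing first $\sum_p(|p|-2)$ and then the number of points. Every member of a point $p$ is an end of an edge private to $p$. If $|p|\ge3$, the private edges of $p$ have no common end, since otherwise we could replace $p$ by those edges and keep planarity.

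**Lemma 13.** *For each cut of $\mathcal T$, the graph $H^*$ has only boundedly many disjoint paths $upv$ with $u,v$ on opposite sides.*

*Proof.* We use the classification of cliques in [5]. In any witness, a clique has at most four vertices, or has all but at most one of its vertices in a single point, or has all its edges covered by three points. Consequently there is a bounded set $\Omega$ of nodes of $H^*$ such that every edge across the cut meets a vertex of $\Omega$ or lies in a point of $\Omega$.

Suppose there are very many disjoint paths $u_ip_iv_i$ across the cut. We may assume that they avoid $\Omega$. Then $u_iv_i$ is not private to $p_i$, so $|p_i|\ge3$. Choose private edges $u_iu_i'$, $v_iv_i'$ and $e_i$ of $p_i$ with $u_i'\notin e_i$. Let $S_i$ be the set of their at most six ends.

By the sunflower lemma and the pigeonhole principle, three of the sets $S_i$ form a sunflower with some core $Z$ such that the petals $S_i\setminus Z$

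- contain $u_i$ and $v_i$,
- contain no vertex of $\Omega$, and
- all meet the same set $\Pi$ of points of $\Omega$.

Every petal vertex has an edge across the cut to $u_i$ or $v_i$, so it lies in a point of $\Pi$. The three sets $\{p_i\}\cup(S_i\setminus Z)$ are disjoint, connected, and adjacent to every node of $Z\cup\Pi$. As $H^*$ has no $K_{3,3}$ minor, $|Z|+|\Pi|\le2$.

Fix one of the three indices, and let $q\in\Pi$ contain $u_i,v_i$. If $\Pi=\{q\}$, each chosen private edge has an end in $Z$. Then $Z=\{u_i'\}$, contradicting the choice of $e_i$.

If $\Pi=\{q,q'\}$, then $Z=\emptyset$ and $u_i'\in q'\setminus q$. The private edge $u_iu_i'$ does not cross the cut. So $u_i'v_i$ does, and it lies in $q'$. Thus $v_i\in q\cap q'$, and $v_iv_i'$ is not private, a contradiction. ∎

*Proof of Proposition 12.* Choosing one private edge from each point of $H^*$ gives a simple planar graph. Orient it with outdegree at most three. This assigns each point to one of its members, its *owner*, with at most three points per owner. Place each point at the leaf of its owner.

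An edge $pv$ of $H^*$ across a cut extends to a path $upv$ across the cut, where $u$ owns $p$. By Lemma 13, these edges have a bounded vertex cover. So the nodes below any tree node fall into boundedly many classes according to their neighbours on the other side. We keep vertices and points in different classes.

Therefore $H^*$ is described by a labelling of $\mathcal T$ over a fixed finite alphabet, that is, by an NLC expression [18]. A leaf label describes at most four nodes, the edges among them, and their classes. An inner label says which pairs of classes from the two subtrees are completely joined, and how the classes are then renamed. The graph $G$ has such a labelling on the same tree, computable in time $O(n^3)$.

Consider $\mathcal T$ with the known labelling for $G$ and an unknown second labelling. Adjacency in both described graphs is definable in monadic second-order logic on the labelled tree. So is the statement that the second graph is a witness of $G$, with planarity expressed by excluded minors. A fixed finite tree automaton therefore recognizes the valid labellings [16].

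Compute bottom-up the automaton states reachable by some second labelling. For finite $k$, also record the size of each vertex class, capped at $k+1$, and the largest current degree in each point class. All points of a class receive the same future neighbours, so these numbers can be updated. Discard records in which a degree exceeds $k$.

There are $k^{O(1)}$ records per tree node, or $O(1)$ if $k=\infty$. An accepting record exists exactly when $G$ has a $k$-witness, and backtracking produces one. ∎

## 6. Proof of Theorem 1

Add the vertices one at a time, maintaining a $k$-witness. If an induced subgraph has none, reject. It remains to solve the following problem $n$ times: given $G$, a vertex $x$ and a $k$-witness $H$ of $G-x$, find a $k$-witness of $G$ if one exists.

By the planar grid theorem and its algorithmic version [10, 15], there is a constant $\omega$ such that, in time $O(n^3)$, we find either a tree decomposition of $H$ of width at most $\omega$ or a $g\times g$ grid minor in $H$.

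In the first case, apply Proposition 12. In the second case, Section 4 either shows that $G$ has no witness or supplies a vertex $v$. Solve the problem recursively for $G-v$, using the restriction of $H$. If $G-v$ has no $k$-witness, neither does $G$. Otherwise Theorem 11 gives a $k$-witness of $G$.

The recursion uses at most $n$ gluings and at most one call to Proposition 12, so it takes time $O(n^5)+k^{O(1)}n$. Over all $n$ vertices, the total is $O(n^6)+k^{O(1)}n^2$. For $k=\infty$ the second term is absent. ∎
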